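\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Rmk}[Prop]{Remark}
\newtheorem*{Rmk*}{Remark}
\newtheorem{Ex}[Prop]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Mas}{\mu_{\mathrm{Maslov}}}
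\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\defect}{def}
\numberwithin{equation}{section}

\begin{document}
\title{Short Reeb chords in arbitrary pre-quantization spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Reeb chords, chord conjecture, pre-quantization spaces, negative line bundles}

\begin{abstract}
We prove Arnold's chord conjecture for all closed Legendrians in all pre-quantization spaces over closed symplectic manifolds, with the optimal bound on the period. For Bohr--Sommerfeld Legendrians and invariant contact forms we give an optimal lower bound for the number of short chords. This strengthens an estimate of Albers and Frauenfelder and removes its asphericity hypothesis. No virtual perturbations are used.
\end{abstract}
\maketitle

\section{Introduction}

\noindent Throughout, $(M,\om)$ is a closed connected symplectic manifold of dimension $2n\geq2$ and $p:\Sigma\to M$ is a pre-quantization space. By this we mean a principal bundle for $S^1=\R/\Z$ with a connection form $\alpha$ such that $d\alpha=p^*\om$. Nothing is assumed about $\pi_2(M)$ or $c_1(TM)$.

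The contact forms for the cooriented contact structure $\ker\alpha$ are the forms $\alpha_h:=\alpha/h$ with $h:\Sigma\to(0,\infty)$. The $S^1$-invariant ones come from functions $H$ on $M$. Given a closed Legendrian $\LL\subset\Sigma$, we write $\RR^1_\LL(h)$ for the set of Reeb chords of $(\alpha_h,\LL)$ with period in $(0,1)$. A chord is nondegenerate if the linearized flow along it carries $T\LL$ to a complement of $T\LL$ in $\ker\alpha$.

\begin{Def}
A closed connected Legendrian $\LL$ is \emph{Bohr--Sommerfeld} if $p|_\LL$ is injective. Then $L:=p(\LL)$ is an embedded Lagrangian and $\om(\pi_2(M,L))\subset\Z$.
\end{Def}

Let $b(L)$ be the sum of the $\Z/2$-Betti numbers of $L$. Let $\PP_L(H)$ be the set of time-one Hamiltonian chords of $H$ that are contractible relative to $L$. We call $H$ nondegenerate if these chords are transverse. We denote by $\gap(H)\in[0,\infty]$ the infimum of the positive differences between their actions, all cappings being allowed.

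Albers and Frauenfelder \cite[Theorem A]{AF} consider a symplectically aspherical pair $(M,L)$ with $\dim M\geq4$. Their Bohr--Sommerfeld pairs of power $N$ yield Bohr--Sommerfeld Legendrians in pre-quantization spaces of $(M,2N\om)$, and the contact form they attach to $H$ is our $\alpha_{2NH}$. For generic $H$ and sufficiently large $N$ and $c$ they prove
\begin{equation}\label{eq:AF}
\#\RR^1_\LL\big(2N(H+c)\big)\;\geq\;\tfrac12\#\PP_L(H)\;\geq\;\tfrac12 b(L).
\end{equation}
Our first result holds for every Bohr--Sommerfeld Legendrian.

\begin{ThmA}
Let $\LL\subset\Sigma$ be Bohr--Sommerfeld, and let $k\geq1$ be an integer with $\om(\pi_2(M,L))\subset k\Z$, for instance $k=1$. Let $H:M\to(0,\infty)$ satisfy $\min_LH>k$. Assume that the Reeb chords of $\alpha_H$ of period at most $1$ with contractible projection are nondegenerate. Then the following hold.
\begin{enumerate}
\item $\#\RR^1_\LL(H)\geq\frac k2\,b(L)$.
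\item If $H$ is nondegenerate and $\gap(H)\geq k$, then $\#\RR^1_\LL(H)\geq\frac k2\big(\#\PP_L(H)+b(L)\big)$.
\item If $\om$ vanishes on $\pi_2(M,L)$, then $\#\RR^1_\LL(H)\geq k\,b(L)$.
\end{enumerate}
\end{ThmA}

Passing from $(\om,H)$ to $(2N\om,2NH)$ preserves the Hamiltonian flow and multiplies actions by $2N$. In the aspherical case every $k$ is allowed, and we obtain the following.

\begin{Cor}\label{cor:AF}
In the setting of \cite{AF}, in any dimension and for any power $N$, let $H>0$ be nondegenerate and let the Reeb chords of $\alpha_{2NH}$ be nondegenerate as in Theorem A. Then
\[
\#\RR^1_\LL(2NH)\geq\tfrac k2\big(\#\PP_L(H)+b(L)\big)
\]
for every positive integer $k$ with $k\leq2N\gap(H)$ and $k<2N\min_LH$.
\end{Cor}

\begin{Rmk*}$ $
\begin{itemize}
\item For $k=2$ the bound is more than twice that of \eqref{eq:AF}, and for fixed $H$ it grows linearly in $N$. No constant has to be added to $H$.
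\item The nondegeneracy assumptions are part of the non-resonance condition of \cite{AF}, which is shown there to be generic if $\dim M\geq4$.
\item In every dimension equality occurs in (1) and (2) for $k=1$, and in (3) for all $k$. In these cases the threshold $\min_LH>k$ cannot be lowered. See Section \ref{sec:examples}.
\end{itemize}
\end{Rmk*}

Our second result puts no condition on the Legendrian or on the contact form.

\begin{ThmB}
For every closed Legendrian $\LL\subset\Sigma$ and every smooth $h:\Sigma\to(0,\infty)$ there is a Reeb chord of $(\alpha_h,\LL)$ of period at most $1/\min h$. In particular, $\RR^1_\LL(h)\neq\emptyset$ whenever $h>1$.
\end{ThmB}

So Arnold's chord conjecture holds in every pre-quantization space. The bound is attained whenever $h$ is constant and $\LL$ is Bohr--Sommerfeld.

The closest earlier result is due to Shelukhin \cite[Theorem 1, Corollary 4]{Sh}. He finds a chord of period at most $2/\min h$ if $M$ is symplectically aspherical, if $M$ is monotone with minimal Chern number at least two, or if $\Sigma$ is Liouville fillable. For general $M$ he obtains the same bound for relatively spin $\LL$, using the virtual techniques of Daemi and Fukaya. He expects that the factor $2$ and the spin condition can both be removed \cite[Remarks 2 and 5]{Sh}, and Theorem B confirms this. Related work of Zhou is announced in \cite{Sh}.

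The chord conjecture was proved by Mohnke \cite{Mo} for boundaries of subcritical Stein domains and by Hutchings and Taubes \cite{HT} in dimension three; see \cite{AA,BC} for further cases. Chords of Legendrian lifts of monotone Lagrangians are studied by Bae, Kang and Kim \cite{BKK}, and lower bounds for chords of real pre-quantization spaces are given by Liu and Xie \cite{LX}.

As in \cite{Mo,Sh}, a Legendrian without short chords produces a Lagrangian in the symplectization $\big((0,\infty)\times\Sigma,\ \lambda=\rho\alpha\big)$. Theorem B then follows from the next statement.

\begin{ThmC}
Every closed Lagrangian $K$ in the symplectization of $\Sigma$ contains a loop $\gamma$ with
\[
0<\int_\gamma\lambda\leq\max_K\rho .
\]
\end{ThmC}

For the proof we adapt Gromov's argument for Lagrangians in $\C^n$ \cite{Gr}, in Sikorav's quantitative form \cite{Si}, to the negative line bundle $E$ associated with $\Sigma$. (A version for hypertight contact manifolds is in \cite{MN}.) There are two obstacles. The fibres of $E$ have no preferred direction in which to perturb the Cauchy--Riemann equation, and the zero section may contain multiply covered spheres of negative Chern number. The new idea is to use as inhomogeneous term the unit section in Coulomb gauge along the disk itself. This non-local equation bounds the integral of $e^{\varphi}$, where $\varphi$ is the Green potential of the area form of the projected disk. A bubble tree of area $m$ gives $e^\varphi$ a singularity $|z|^{-m}$, so that $m=1$. All bubbles are therefore simple, and classical transversality suffices.

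Theorem A is proved with Chekanov's Floer theory below the bubbling threshold \cite{Ch}. We count how often actions cross the ends of a window of length $k$. Crossing arguments of this kind appear in \cite{CFP} for generating functions and in \cite{DS} for barcodes.

\begin{Rmk}
Theorems A and B cannot be merged into a Betti number estimate for all Legendrians, see Example \ref{ex:one}. We do not decide whether Theorem A(1) holds for non-invariant contact forms. Nor do we treat periodic Reeb flows with exceptional orbits, for which the analogue of Theorem B is expected in \cite{Sh}.
\end{Rmk}

\setcounter{tocdepth}{1}
\tableofcontents

\subsubsection*{Organization of the article}
Section \ref{sec:floer} collects the facts from Floer theory needed for Theorem A. Section \ref{sec:disks} is independent of it and contains the proof of Theorem C. Theorems A and B are derived in Section \ref{sec:applications}. Section \ref{sec:examples} shows that they are sharp. Appendix \ref{app:trans} supplies the transversality argument used in Section \ref{sec:disks}.

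\section{Floer homology in short action windows}\label{sec:floer}

Let $L\subset M$ be a closed connected Lagrangian with $\om(\pi_2(M,L))\subset k\Z$. We keep the sign conventions of \cite{AF}. Thus $\om(X_H,\cdot)=dH$, and a path $x:[0,1]\to M$ with ends on $L$, capped by a half disk $\bar x$, has action
\[
\A_H(x)=-\int\bar x^*\om-\int_0^1H(t,x(t))\,dt .
\]
Modulo $k$ this does not depend on $\bar x$. A \emph{generator} of action $a\in\R$ is a pair $(x,a)$ with $x\in\PP_L(H)$ and $a\equiv\A_H(x)$ modulo $k$. The actions of the generators form a closed set $\Spec(H)$. A \emph{window} for $H$ is an open interval $I$ of length at most $k$ whose ends are not in $\Spec(H)$.

Let $I$ be a window, and make $H$ nondegenerate by a small time-dependent perturbation if necessary. Form the $\Z/2$-vector space on the generators with action in $I$. The coefficient of $(x',a')$ in $\partial(x,a)$ is the number of isolated Floer strips from $x$ to $x'$ of energy $a-a'$. These strips have energy less than $k$, and so do the continuation strips of increasing homotopies between generators in $I$. A nonconstant holomorphic sphere or disk has area at least $k$, so nothing bubbles off. Floer's construction \cite{Fl} therefore gives ungraded groups $\HF^I(H)$ with the following standard properties; see \cite{Ch,Oh,KS}.

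\begin{itemize}
\item[(F1)] If $(a_0,a_2)$ is a window and $a_1\in(a_0,a_2)\setminus\Spec(H)$, there is an exact triangle
\[
\HF^{(a_0,a_1)}(H)\to\HF^{(a_0,a_2)}(H)\to\HF^{(a_1,a_2)}(H)\to\HF^{(a_0,a_1)}(H).
\]
A quotient map followed by an inclusion gives a map $\iota:\HF^I(H)\to\HF^{I+\delta}(H)$ for overlapping windows $I$ and $I+\delta$ with $\delta>0$. These maps are compatible with composition.
\item[(F2)] If $H<H'$ and $I$ is a window for both, there is a continuation map $\HF^I(H)\to\HF^I(H')$. These maps are functorial and commute with $\iota$. The map is an isomorphism if $I$ is a window throughout an increasing homotopy from $H$ to $H'$. It is zero if $H'-H>k$, because it then lowers the action by more than $k$.
\item[(F3)] If $H>0$ is autonomous and $\tau>0$ is small, then $\Spec(\tau H)\subset(-1,0)+k\Z$ and $\HF^{(-1,0)}(\tau H)\cong \mathrm H_*(L;\Z/2)$.
\end{itemize}

\section{Holomorphic disks in negative line bundles}\label{sec:disks}

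\subsection{The setting}

Let $p:E\to M$ be the Hermitian line bundle with unit circle bundle $\Sigma$. It carries the connection for which $\nabla e=2\pi i\,(e^*\alpha)\,e$ for local unit sections $e$, and $c_1(E)=-[\om]$. We identify $M$ with the zero section and put $\rho(w)=\pi|w|^2$. Then $E\setminus M$ is the symplectization of $\Sigma$, and $\lambda=\rho\alpha$ extends smoothly to $E$. In the splitting of $TE$ into horizontal and vertical parts,
\[
d\lambda=\rho\,p^*\om+\om^{\mathrm{vert}},
\]
where $\om^{\mathrm{vert}}$ is the area form of the fibres.

We fix an $\om$-compatible almost complex structure $J$ on $M$ for which all simple spheres are regular \cite[Chapter 3]{MS}. We extend it to $E$ by lifting it horizontally and using $i$ on the fibres. Put
\[
\|\xi\|^2:=d\lambda(\xi,J\xi)=\rho\,|p_*\xi|^2+|\xi^{\mathrm{vert}}|^2 .
\]
This is a Riemannian metric on $E\setminus M$ which degenerates along $M$.

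Let $\D$ be the closed unit disk with coordinate $z=s+it$. We write a map $u:\D\to E$ as $u=(v,w)$, where $v=p\circ u$ and $w$ is a section of $v^*E$. The components of $\dbar u:=\frac12(\partial_su+J\partial_tu)$ are $\dbar v$ and $\dbar w=\frac12(\nabla_sw+i\nabla_tw)$. Pointwise,
\begin{equation}\label{eq:energy}
\|du\|^2=2\,d\lambda(\partial_su,\partial_tu)+4\|\dbar u\|^2,\qquad d\lambda(\partial_su,\partial_tu)\geq-\|\dbar u\|^2 .
\end{equation}

For the rest of this section we suppose that $K$ is a counterexample to Theorem C. We may take $K$ connected and, after scaling, $\max_K|w|=1$. The periods of $\lambda|_K$ then form a subgroup of $\R$ that misses $(0,\pi]$. This subgroup is discrete, so we can fix $a>\pi$ such that
\begin{equation}\label{eq:assumption}
\lambda|_K\text{ has no period in }(0,a).
\end{equation}

\begin{Lemma}\label{lem:curves}
Every nonconstant $J$-holomorphic sphere in $E$ lies in $M$. Every nonconstant $J$-holomorphic disk $u$ with boundary on $K$ satisfies $\int u^*d\lambda\geq a$.
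\end{Lemma}

\begin{proof}
By \eqref{eq:energy} a holomorphic map has $\int u^*d\lambda\geq0$. If equality holds, $u$ is locally constant on the open set $\{w\neq0\}$, which is then also closed. Hence $u$ is constant or lies in $M$. Now apply Stokes' theorem and \eqref{eq:assumption}.
\end{proof}

To measure energy we need a nondegenerate form. Choose $F:[0,\infty)\to(0,\infty)$ with $F'>0$ and $F(\rho)=\rho$ for $\rho\geq\frac12\min_K\rho$. Then
\[
\Omega:=d\big(F(\rho)\alpha\big)=F(\rho)\,p^*\om+F'(\rho)\,\om^{\mathrm{vert}}
\]
extends to a symplectic form on $E$. It is compatible with $J$, and $K$ is Lagrangian for it. We denote its metric by $|\cdot|_\Omega$.

\subsection{The perturbed equation}

Fix $x_0\in K$ and $q>4$. Let $\B$ be the Banach manifold of maps $u\in W^{1,q}(\D,E)$ with $u(\partial\D)\subset K$ and $u(1)=x_0$. Let $\B_0$ be the component of the constant map. For $u=(v,w)\in\B$ we put
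\begin{equation}\label{eq:green}
\varphi_v(z):=\int_\D G(z,\cdot)\,v^*\om,\qquad G(z,\zeta):=\log\left|\frac{1-\bar\zeta z}{z-\zeta}\right| .
\end{equation}
Thus $\varphi_v=0$ on $\partial\D$, and $-\frac1{2\pi}{*d\varphi_v}$ is a primitive of $v^*\om$. Any lift of $v$ to $\Sigma$ pulls $\alpha$ back to another primitive. The two differ by an exact form, so the following definition makes sense.

\begin{Def}
The \emph{Coulomb frame} $e_v:\D\to\Sigma$ is the unique lift of $v$ with
\[
e_v^*\alpha=-\tfrac1{2\pi}{*d\varphi_v},\qquad e_v(1)=x_0/|x_0| .
\]
\end{Def}

We have $\dbar e_v=(\partial_{\bar z}\varphi_v)\,e_v$. Hence for complex functions $f$
\begin{equation}\label{eq:frame}
\dbar(fe_v)=\exp(-\varphi_v)\,\partial_{\bar z}\big(\exp(\varphi_v)f\big)\,e_v .
\end{equation}

We would like to study the equations $\dbar v=0$, $\dbar w=c\,e_v$. For transversality we add a small perturbation. Fix vector fields $X_1,\dots,X_l$ that span $TM$ at every point. For $\eta=(\eta_0,\eta_1,\dots,\eta_l)\in C^\infty(\D,\C\times\R^l)$ put $X_\eta(z,x)=\sum_{j\geq1}\eta_j(z)X_j(x)$. We call $\eta$ \emph{$\eps$-small} if $|\eta_0|<\eps$ and $|X_\eta|<\eps$. Let $\M$ be the set of pairs $(c,u)\in[0,2]\times\B_0$ that solve
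\begin{equation}\label{eq:main}
\dbar v=c\,X_\eta(z,v),\qquad \dbar w=c\,(1+\eta_0)\,e_v .
\end{equation}
The right-hand sides are of class $W^{1,q}$. By elliptic regularity \cite[Appendix B]{MS}, solutions lie in $W^{2,q}\subset C^1$.

\subsection{A priori estimates}

\begin{Lemma}\label{lem:iso}
There is a constant $C_0$ such that $|\int_\gamma\lambda|\leq C_0\ell^2$ for every $C^1$-loop $\gamma$ in $E$, where $\ell=\int\|\dot\gamma\|$.
\end{Lemma}

\begin{proof}
Both sides vanish for loops in $M$ and are quadratic under fibrewise scaling. So we may assume $\max_\gamma|w|=1$. If $\ell$ is below a small constant $\ell_0$, then $\gamma$ lies in a small ball in $\{\frac12\leq|w|\leq2\}$. There the metric is nondegenerate and the usual local isoperimetric inequality applies. If $\ell\geq\ell_0$, then $|\lambda(\xi)|\leq\frac12|w|\,\|\xi\|$ gives $|\int_\gamma\lambda|\leq\ell/2\leq\ell^2/(2\ell_0)$.
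\end{proof}

\begin{Prop}\label{prop:estimates}
There are constants $\eps,\beta,C>0$ such that for every $\eps$-small $\eta$ and every $(c,u)\in\M$ the following hold.
\begin{enumerate}
\item $c\int_\D\exp(\varphi_v)\,ds\,dt\leq2\pi$ and $c\leq\frac32$.
\item $|w|\leq C$. If $d=1-|z_0|>0$ and $|z-z_0|\leq d/4$, then
\[
\big||w(z)|-|w(z_0)|\big|\leq C\big(|z-z_0|/d\big)^\beta .
\]
\item $\int_\D|du|_\Omega^2\leq Cc^2$.
\item $\int_Su^*d\lambda\leq\frac12(\pi+a)$ for every measurable $S\subset\D$.
\end{enumerate}
\end{Prop}

\begin{proof}
Write $w=\exp(-\varphi_v)\,g\,e_v$. By \eqref{eq:frame}, $\partial_{\bar z}g=c(1+\eta_0)\exp(\varphi_v)$. On $\partial\D$ we have $|g|=|w|\leq1$. Taking real parts and using Stokes' theorem gives
\[
c(1-\eps)\int_\D\exp(\varphi_v)\leq\Big|\int_\D\partial_{\bar z}g\Big|=\frac12\Big|\int_{\partial\D}g\,dz\Big|\leq\pi .
\]
Moreover $\om(\partial_sv,\partial_tv)\geq-|\dbar v|^2\geq-4\eps^2$ and $\int_\D G(z,\cdot)\leq\pi/2$, so $\varphi_v\geq-2\pi\eps^2$. Therefore
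\begin{equation}\label{eq:c}
c\leq\exp(2\pi\eps^2)/(1-\eps),
\end{equation}
and (1) holds for small $\eps$.

Put $\kappa=\max\|\dbar u\|$. Since $u\in\B_0$, we have $\int u^*d\lambda=0$, and \eqref{eq:energy} gives $\int_\D\|du\|^2\leq4\pi\kappa^2$. For a disk $B_\delta\subset\D$ of radius $\delta$ about $z_1$ set
\[
\mathcal E(\delta)=\int_{B_\delta}\|du\|^2+4\pi\kappa^2\delta^2 .
\]
By \eqref{eq:energy}, Lemma \ref{lem:iso} and the Cauchy--Schwarz inequality,
\[
\mathcal E(\delta)\leq4\pi C_0\,\delta\int_{\partial B_\delta}\|du\|^2+8\pi\kappa^2\delta^2\leq\frac{\delta}{2\beta}\,\mathcal E'(\delta),\qquad\text{where }\frac1{2\beta}:=\max\{4\pi C_0,1\}.
\]
Integrating this inequality and using $\big|d|w|\big|\leq\|du\|$ we find
\[
\int_{B_\delta}\big|d|w|\big|^2\leq8\pi\kappa^2\Big(\frac{\delta}{1-|z_1|}\Big)^{2\beta}.
\]
Morrey's Dirichlet growth theorem \cite[Theorem 7.19]{GT} now gives the H\"older estimate in (2) with constant $C_1\kappa$. Here and below the constants $C_i$ depend only on $\beta$.

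The function $\psi=\max\{|w|-1,0\}$ vanishes on $\partial\D$. By Hardy's inequality,
\[
\int_\D\frac{\psi^2}{(1-|z|)^2}\leq4\int_\D|d\psi|^2\leq16\pi\kappa^2 .
\]
So the mean of $\psi$ over the disk of radius $d/4$ about $z_0$ is at most $C_2\kappa$. Together with the H\"older estimate this yields $\max|w|\leq1+C_3\kappa$. On the other hand, \eqref{eq:main} gives
\begin{equation}\label{eq:kappa}
\kappa\leq c\,\big(1+\eps+\sqrt\pi\,\eps\max|w|\big).
\end{equation}
For small $\eps$ these two inequalities bound $\max|w|$ and $\kappa$ uniformly. This proves (2).

Since $\int u^*\Omega=0$, we have $\int|du|^2_\Omega=4\int|\dbar u|_\Omega^2$, and (3) follows from the bound on $|w|$. Finally, by \eqref{eq:energy},
\[
\int_Su^*d\lambda=-\int_{\D\setminus S}u^*d\lambda\leq\pi\kappa^2 .
\]
By \eqref{eq:c} and \eqref{eq:kappa} we have $\kappa\leq1+O(\eps)$. As $a>\pi$, this gives (4) for small $\eps$.
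\end{proof}

From now on $\eps$ is fixed as in Proposition \ref{prop:estimates}, and $\eta$ is $\eps$-small.

\subsection{Compactness}

We first check that the non-local term does not disturb the usual rescaling argument.

\begin{Lemma}\label{lem:bubbling}
Let $(c_\nu,u_\nu)\in\M$ and $\hat u_\nu(z)=u_\nu(\zeta_\nu+\delta_\nu z)$ with $\zeta_\nu\in\D$, where either $(\zeta_\nu,\delta_\nu)=(0,1)$ for all $\nu$, or $\delta_\nu\to0$. After passing to a subsequence the following hold.
\begin{enumerate}
\item The domains converge to $\D$, to a closed half plane, or to $\C$. The maps $\hat u_\nu$ converge in $C^1_{\mathrm{loc}}$, up to the boundary, outside a finite set $Z$.
\item At each point of $Z$ a nonconstant $J$-holomorphic sphere in $M$ bubbles off.
\item If the limit domain is a half plane, the limit map is a constant in $K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Proposition \ref{prop:estimates} the maps stay in a compact set and have bounded energy. From \eqref{eq:green} we get
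\[
|d\varphi_v(z)|\leq2\int_\D\frac{|v^*\om|(\zeta)}{|z-\zeta|},
\]
and this inequality keeps its form under rescaling. The total mass of $|v_\nu^*\om|$ is bounded. Hence on any relatively open set where $|d\hat u_\nu|_\Omega$ is uniformly bounded, the rescaled Coulomb frames have locally bounded derivatives. Elliptic estimates \cite[Appendix B]{MS} then give local $W^{2,q}$-bounds for $\hat u_\nu$, and so a subsequence converges there in $C^1_{\mathrm{loc}}$.

If $\delta_\nu\to0$, the inhomogeneous term is $O(\delta_\nu)$. Any limit, defined outside a finite set, is then $J$-holomorphic of finite energy. It extends to a sphere or to a disk with boundary on $K$. By Proposition \ref{prop:estimates}(4) its $d\lambda$-area is less than $a$. So by Lemma \ref{lem:curves} it is constant or a sphere in $M$. This gives (3).

Where the gradients blow up, rescaling with Hofer's lemma \cite[Section 4.6]{MS} produces a nonconstant limit of this kind. It is a sphere in $M$ and takes up $\Omega$-area at least $F(0)$. After passing to a subsequence this happens at only finitely many points, which proves (1) and (2).
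\end{proof}

For an interior point $z_j$ of $\D$, let $\chi_j$ be the automorphism of $\D$ with $\chi_j(z_j)=0$ and $\chi_j(1)=1$. Then $G(\cdot,z_j)=-\log|\chi_j|$.

\begin{Def}\label{def:broken}
A \emph{broken solution} with $m\geq1$ spheres consists of $c\in(0,2)$, a map $u=(v,w)\in\B$, distinct interior points $z_1,\dots,z_m$ of $\D$, and $J$-holomorphic spheres $\sigma_1,\dots,\sigma_m$ in $M$ of $\om$-area $1$, such that
\begin{gather}
\dbar v=c\,X_\eta(z,v),\qquad\dbar w=c\,(1+\eta_0)\prod_{j=1}^m\frac{\chi_j}{|\chi_j|}\;e_v,\label{eq:broken}\\
u(z_j)\in\sigma_j(S^2)\subset M\subset E\qquad(j=1,\dots,m),\label{eq:incidence}\\
\Mas(u)=-2\sum_{j=1}^m\big(\langle c_1(TM),[\sigma_j]\rangle-1\big).\label{eq:maslov}
\end{gather}
\end{Def}

\begin{Prop}\label{prop:compact}
If there is no broken solution, then $\M$ is compact.
\end{Prop}

\begin{proof}
Let $(c_\nu,u_\nu)\in\M$. We may assume that $c_\nu\to c$ and that $u_\nu\to u=(v,w)$ outside a finite set $Z$ as in Lemma \ref{lem:bubbling}. If $Z=\emptyset$, the sequence converges in $\M$. Suppose that $Z=\{z_1,\dots,z_m\}$ with $m\geq1$. Then $0<c\leq\frac32$ by parts (1) and (3) of Proposition \ref{prop:estimates}. We construct a broken solution.

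\medskip
\noindent\underline{Step 1:} \emph{The points $z_j$ are interior, and $w(z)\to0$ as $z\to z_j$.}

Since the bubble at $z_j$ lies in $M$, there are points $\zeta_\nu\to z_j$ with $|w_\nu(\zeta_\nu)|\to0$. For large $\nu$ they are interior, because $K\cap M=\emptyset$. Suppose that $z_j\in\partial\D$, and rescale at $\zeta_\nu$ with $\delta_\nu=1-|\zeta_\nu|$. The limit domain is a half plane, so the limit $(\hat v,\hat w)$ is a constant in $K$. But Proposition \ref{prop:estimates}(2) gives $|\hat w(z)|\leq C|z|^\beta$ near $0$, so this constant lies in $M$. This is a contradiction. Hence $z_j$ is interior, and the same estimate gives $|w(z)|=O(|z-z_j|^\beta)$.

\medskip
\noindent\underline{Step 2:} \emph{At each $z_j$ exactly one sphere bubbles off, and its area is $1$.}

The first equation in \eqref{eq:main} involves $v_\nu$ alone. It says that the graph of $v_\nu$ is holomorphic in $\D\times M$, for a convergent sequence of tame almost complex structures. We apply Gromov compactness near $z_j$ \cite[Chapters 4, 5 and 8]{MS}. It shows that $v$ extends smoothly over $z_j$ and that, as measures,
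\[
v_\nu^*\om\rightharpoonup v^*\om+\sum_jm_j\delta_{z_j}.
\]
Here $m_j$ is the total area of a nontrivial tree of $J$-holomorphic spheres attached at $v(z_j)$. As $\om$ is integral, each nonconstant sphere has positive integer area. By \eqref{eq:green},
\begin{equation}\label{eq:philimit}
\varphi_{v_\nu}\longrightarrow\varphi_v-\sum_jm_j\log|\chi_j|\qquad\text{in }C^1_{\mathrm{loc}}(\D\setminus Z).
\end{equation}
Fatou's lemma and Proposition \ref{prop:estimates}(1) give
\[
\int_\D\exp(\varphi_v)\prod_j|\chi_j|^{-m_j}\leq\frac{2\pi}c<\infty .
\]
The function $\varphi_v$ is bounded, and $|z|^{-2}$ is not integrable near $0$. So $m_j=1$. The tree at $z_j$ therefore has a single nonconstant sphere $\sigma_j$, which has area $1$ and passes through $v(z_j)$. With Step 1 this gives \eqref{eq:incidence}.

\medskip
\noindent\underline{Step 3:} \emph{Equations \eqref{eq:broken} and \eqref{eq:maslov} hold.}

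By \eqref{eq:philimit} the frames $e_{v_\nu}$ converge on $\D\setminus Z$ to a lift $e$ of $v$ with
\[
e(1)=e_v(1),\qquad e^*\alpha=e_v^*\alpha+\tfrac1{2\pi}\sum_jd\arg\chi_j .
\]
Hence $e=\prod_j(\chi_j/|\chi_j|)\,e_v$, and \eqref{eq:broken} holds on $\D\setminus Z$. Since $w$ and $\dbar w$ are bounded, it holds weakly on all of $\D$. Thus $w\in W^{1,q}$ and $u\in\B$.

For large $\nu$ the map $u_\nu$ is homotopic to $u$ with a sphere inserted at each $z_j$. Since $p$ is a homotopy equivalence, this sphere represents $[\sigma_j]$. Now \eqref{eq:maslov} follows from $\Mas(u_\nu)=0$ and $c_1(TE)=p^*\big(c_1(TM)-[\om]\big)$.
\end{proof}

\subsection{Index considerations}

A sphere of area $1$ is simple, hence regular by our choice of $J$. For a class $B$ with $\om(B)=1$, the unparametrized $J$-holomorphic spheres in class $B$ with one marked point thus form a manifold $\mathcal U_B$ of dimension $2n+2c_1(B)-4$. Here $c_1=c_1(TM)$. The evaluation map $\mathrm{ev}:\mathcal U_B\to M\subset E$ is smooth.

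\begin{Prop}\label{prop:generic}
There is an $\eps$-small $\eta$ for which no broken solution exists and $\M$ is a one-dimensional manifold with exactly one boundary point.
\end{Prop}

\begin{proof}
For $c=0$ the only solution is the constant $x_0$, by Proposition \ref{prop:estimates}(3). The linearization in $u$ at this solution is the standard operator $\dbar$ on maps $(\D,\partial\D,1)\to(\C^{n+1},\R^{n+1},0)$, which is an isomorphism. So near $(0,x_0)$ the space $\M$ is a half-open interval. There are no solutions with $c=2$.

By Lemma \ref{lem:trans}, for generic $\eta$ the solutions with $0<c<2$ form a manifold of dimension $1+\Mas(u)=1$. By the same lemma, the broken solutions with marked spheres in the classes $B_1,\dots,B_m$ form a manifold of dimension
\[
1+\Mas(u)+2m+\sum_{j=1}^m\big(2n+2c_1(B_j)-4\big)-m(2n+2).
\]
By \eqref{eq:maslov} this equals $1-2m<0$, so there are none.
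\end{proof}

\begin{proof}[Proof of Theorem C]
If $K$ were a counterexample, Propositions \ref{prop:compact} and \ref{prop:generic} would give a compact one-dimensional manifold with exactly one boundary point.
\end{proof}

\section{Applications to Reeb chords}\label{sec:applications}

A Reeb vector field is nowhere tangent to $\LL$. So the periods of the Reeb chords are bounded away from $0$ and form a closed subset of $\R$.

\subsection{Arbitrary contact forms}

\begin{proof}[Proof of Theorem B]
We use Mohnke's construction \cite{Mo}. Let $\phi^t$ be the Reeb flow of $\alpha_h$ and put $T_0=1/\min h$. Suppose there is no chord of period at most $T_0$. Then there is none of period at most $T$, for some $T>T_0$. So $(x,t)\mapsto\phi^t(x)$ embeds $\LL\times[0,T]$ in $\Sigma$, and it pulls $\alpha_h$ back to $dt$. The embedding
\[
\Psi:\LL\times(0,1)\times(0,T)\to(0,\infty)\times\Sigma,\qquad\Psi(x,s,t)=\Big(\frac{s}{h(\phi^t(x))},\,\phi^t(x)\Big)
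\]
satisfies $\Psi^*\lambda=s\,dt$ and $\rho\circ\Psi<T_0$. Choose an embedded circle $\Gamma\subset(0,1)\times(0,T)$ that encloses an area $A>T_0$. Then $K=\Psi(\LL\times\Gamma)$ is a closed Lagrangian. The periods of $\lambda|_K$ lie in $A\Z$, while $\max_K\rho<A$. This contradicts Theorem C.
\end{proof}

\subsection{Invariant contact forms}

Now let $\LL$ be Bohr--Sommerfeld and $H:M\to(0,\infty)$. We regard a contractible Hamiltonian chord of $H$ of period $\tau$ as an element of $\PP_L(\tau H)$. Part (1) of the next lemma is the correspondence between Reeb chords and quantized chords from \cite{AF}.

\begin{Lemma}\label{lem:quantized}$ $
\begin{enumerate}
\item The Reeb chords of $\alpha_H$ of period $\tau$ with contractible projection correspond bijectively to the chords $x\in\PP_L(\tau H)$ with $\A_{\tau H}(x)\in\Z$. The Reeb chord is nondegenerate if and only if $x$ is transverse.
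\item A transverse chord in $\PP_L(\tau_0H)$ belongs to a locally unique smooth family $x_\tau\in\PP_L(\tau H)$, defined for $\tau$ near $\tau_0$. Along it, $\frac d{d\tau}\A_{\tau H}(x_\tau)=-H(x_\tau)\leq-\min_LH$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The Reeb vector field of $\alpha_H$ is $HR-X_H^{\mathrm{hor}}$, where $R$ generates the circle action. Its backward flow covers the Hamiltonian flow of $H$. So a chord $x$ of period $\tau$ has a unique lift $y$ to a backward Reeb trajectory starting on $\LL$. This lift ends at $\exp(2\pi i\theta)y'$ for some $y'\in\LL$ and $\theta\in\R$. Close it up by the fibre segment to $y'$ and by the lift to $\LL$ of the part of $\partial\bar x$ lying in $L$. Integrating $\alpha$ over this loop gives
\[
-\tau H(x)-\theta\equiv\int\bar x^*\om\pmod 1 .
\]
Thus $\theta\equiv\A_{\tau H}(x)$, and $y$ ends on $\LL$ exactly if the action is an integer. The map $p_*$ identifies $(\ker\alpha,T\LL)$ with $(TM,TL)$ and intertwines the linearized flows. This proves (1).

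Part (2) follows from the implicit function theorem, since $x_\tau$ is a critical point of $\A_{\tau H}$ and $H$ is constant along it.
\end{proof}

For a linear map $f$ between finite-dimensional spaces put $\defect f=\dim\ker f+\dim\operatorname{coker}f$. This number is subadditive under composition. For a map in an exact triangle it is the dimension of the third term.

\begin{proof}[Proof of Theorem A]
The Hamiltonian trajectories through $L$ stay in $\{H\geq\min_LH\}$. After changing $H$ outside a neighbourhood of this set we may therefore assume $\min_MH>k$.

Fix $j\in\{0,\dots,k-1\}$ and put $I=(j-k,j)$. Let $n_j(\tau)$ be the number of chords $x\in\PP_L(\tau H)$ with $\A_{\tau H}(x)\equiv j$ modulo $k$, and let $n_j=\sum_{0<\tau<1}n_j(\tau)$. Nondegenerate Reeb chords are isolated, so $\sum_{0<\tau\leq1}n_j(\tau)$ is finite. By Lemma \ref{lem:quantized},
\begin{equation}\label{eq:sum}
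\#\RR^1_\LL(H)\geq n_0+\dots+n_{k-1}.
\end{equation}
The interval $I$ is a window for $\tau H$ exactly if $n_j(\tau)=0$. In that case we put $V(\tau)=\HF^I(\tau H)$.

\medskip
\noindent\underline{Step 1:} \emph{Let $\tau_0\in(0,1]$, and let $\tau_-<\tau_0<\tau_+$ be close to $\tau_0$. Then the continuation map $f:V(\tau_-)\to V(\tau_+)$ satisfies $\defect f\leq2n_j(\tau_0)$.}

Choose $\delta>0$ small and then $\tau_\pm$ close to $\tau_0$. For $\tau\in[\tau_-,\tau_+]$ the generators of $\tau H$ with action in $[j-\delta,j+\delta]$ are then given by the $n_j(\tau_0)$ transverse families of Lemma \ref{lem:quantized}(2). Their actions lie in $(j,j+\delta)$ for $\tau<\tau_0$ and in $(j-\delta,j)$ for $\tau>\tau_0$. The same holds with $j-k$ in place of $j$. By (F1) the outer maps in
\[
\HF^{I-\delta}(\tau_-H)\xrightarrow{\ \iota\ }V(\tau_-)\xrightarrow{\ f\ }V(\tau_+)\xrightarrow{\ \iota\ }\HF^{I+\delta}(\tau_+H)
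\]
are isomorphisms. By (F2) this composition equals
\[
\HF^{I-\delta}(\tau_-H)\xrightarrow{\ \cong\ }\HF^{I-\delta}(\tau_+H)\longrightarrow\HF^{(j-k+\delta,\,j-\delta)}(\tau_+H)\longrightarrow\HF^{I+\delta}(\tau_+H).
\]
The last two maps lie in exact triangles whose third terms belong to the windows $(j-k-\delta,j-k+\delta)$ and $(j-\delta,j+\delta)$. Each of these terms has dimension at most $n_j(\tau_0)$. This proves the claim.

\medskip
\noindent\underline{Step 2:} \emph{For small $\delta>0$ we have}
\begin{equation}\label{eq:count}
2n_j\geq b(L)+\dim\HF^{I-\delta}(H).
\end{equation}

Let $\tau>0$ be small and let $f:V(\tau)\to V(1-\tau)$ be the continuation map. By (F2), continuation is an isomorphism over any interval on which $n_j(\cdot)$ vanishes. So Step 1 gives $\defect f\leq2n_j$. On the other hand $(1-2\tau)H>k$, so $f=0$ and
\[
\defect f=\dim V(\tau)+\dim V(1-\tau).
\]
The interval $I$ meets $(-1,0)+k\Z$ exactly in $(-1,0)$, so $\dim V(\tau)=b(L)$ by (F3). The argument of Step 1 with $\tau_0=1$ shows
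\[
V(1-\tau)\cong\HF^{I-\delta}\big((1-\tau)H\big)\cong\HF^{I-\delta}(H).
\]
This proves \eqref{eq:count}.

\medskip
\noindent\underline{Step 3:} \emph{Conclusion.}

Assertion (1) follows from \eqref{eq:sum} and \eqref{eq:count}.

In case (2), each $x\in\PP_L(H)$ gives exactly one generator in $I-\delta$. A strip counted by the differential would have energy in $(0,k)$. Its energy is a difference of two actions of capped chords, so $\gap(H)\geq k$ excludes such strips. Hence $\dim\HF^{I-\delta}(H)=\#\PP_L(H)$.

In case (3) the action is real-valued, and Floer's full complex is defined. Its homology has dimension $b(L)$ \cite{Fl}. The complex defining $\HF^{I-\delta}(H)$ is its associated graded complex for the filtration by the action levels $j-\delta+k\Z$. Hence $\dim\HF^{I-\delta}(H)\geq b(L)$.

In both cases \eqref{eq:sum} and \eqref{eq:count} complete the proof.
\end{proof}

\begin{Rmk}
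If one allows constants that depend on more than the actions and $\min_LH$, then Lemma \ref{lem:quantized} alone improves \eqref{eq:AF}, with no assumption on the Reeb chords. Let $H$ be nondegenerate. Its time-one chords extend to disjoint families over an interval $(1-\delta,1]$ with $\delta=\delta(H)>0$. For $(2N\om,2N(H+c))$ the action along each family sweeps out an open interval of length at least $2N\delta(c+\min_LH)$. So for every $N$ and every $c>-\min H$,
\[
\#\RR^1_\LL\big(2N(H+c)\big)\geq\big(2N\delta(c+\min\nolimits_LH)-1\big)\,\#\PP_L(H).
\]
\end{Rmk}

\section{Sharpness and a counterexample}\label{sec:examples}

The tori below carry the form $\sum dx_i\wedge dy_i$.

\begin{Ex}\label{ex:torus}
Let $M=\R^{2n}/\Z^{2n}$ and $L=\{y=0\}$. After adding a closed one-form to the connection, $L$ lifts to a Bohr--Sommerfeld Legendrian. Let $H=c+\delta\sum_i\cos2\pi x_i$, where $c>0$ is not an integer and $\delta>0$ is small. The Hamiltonian chords of period $\tau\leq1$ are the constant chords at the $2^n$ critical points of $H|_L$. They are transverse and have action $-\tau H$. So
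\[
\#\RR^1_\LL(H)=\lfloor c\rfloor\,2^n=\lfloor c\rfloor\,b(L).
\]
For $k<c<k+1$ we have equality in Theorem A(3), and for $c<k$ its conclusion fails. For $c<1$ there is no short chord at all.
\end{Ex}

\begin{Ex}
The factor $\frac12$ in Theorem A is optimal. Let $r=\pi^{-1/2}$, let $\kappa$ be large, and let $\ell>\kappa+2$ be an integer. In $\R^2/(\ell\Z)^2$ the circle $L$ of radius $r$ about $0$ encloses area $1$, so it has a Bohr--Sommerfeld lift. Choose $H>0$ with $H=\kappa(y+r)+2$ near $\{|y|\leq r\}$. On this strip the flow is translation in $x$ with speed $\kappa$.

The Hamiltonian chords of period $\tau\leq1$ form two families, at the heights $y=\pm\sqrt{r^2-\kappa^2\tau^2/4}$. They are transverse for $\tau<2r/\kappa$, and they merge and disappear at $\tau=2r/\kappa$. By Lemma \ref{lem:quantized}(2), along these families $-\A$ increases from $0$ to
\[
\int_0^{2r/\kappa}\Big(\kappa r+2\pm\kappa\sqrt{r^2-\kappa^2\tau^2/4}\Big)d\tau=\frac2\pi\pm\frac12+\frac{4r}\kappa .
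\]
For large $\kappa$ these two numbers lie in $(1,2)$ and $(0,1)$. So there is exactly one Reeb chord of period at most $1$, and it is nondegenerate.

Now take the product with the pair from Example \ref{ex:torus} in dimension $2n-2$, and add $\delta\sum_i\cos2\pi x_i$ to $H$. This gives a Lagrangian $n$-torus $L$ with $\min_LH>1$, $\PP_L(H)=\emptyset$ and $\#\RR^1_\LL(H)=2^{n-1}=\frac12b(L)$.
\end{Ex}

\begin{Ex}\label{ex:one}
Without the Bohr--Sommerfeld condition there is no estimate by Betti numbers, even for invariant forms. By \cite{EEMS}, every closed connected orientable $3$-manifold has an exact Lagrangian immersion into $\R^6$ with exactly one double point, which is transverse. After a small perturbation it lifts to an embedded Legendrian $Q\subset(\R^7,d\theta+\sum x_idy_i)$ with a single Reeb chord, which is nondegenerate.

Let $M$ be a large $6$-torus, and use these coordinates on $\Sigma$ over a ball of radius $3$. Fix $c>4$ and choose $H>1$ with $H=c+y_1$ on this ball. There the Reeb vector field is $H\partial_\theta-\partial_{x_1}$. Let $\LL_s$ be the image of $Q$ under $(x,y,\theta)\mapsto(sx,sy,s^2\theta)$.

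Consider a chord of $\LL_s$ of period $\tau\leq1$. The coordinate $x_1$ shows that $\tau=O(s)$, and then the coordinate $\theta$ shows that $\tau=O(s^2)$. Under the rescaling, $s^{-2}\alpha_H$ converges smoothly on compact sets to $c^{-1}(d\theta+\sum x_idy_i)$. So for small $s$ the Legendrian $\LL_s$ has exactly one chord of period at most $1$, and this chord is nondegenerate. The Betti numbers of $Q$ can be arbitrarily large.
\end{Ex}

\appendix
\section{Transversality}\label{app:trans}

We use the notation of Section \ref{sec:disks}. Fix $m\geq0$ and classes $B_1,\dots,B_m$ of area $1$. Let $\mathcal N_\eta$ be the set of tuples $(c,u,\mathbf z,\boldsymbol\sigma)$ that satisfy \eqref{eq:broken} and $u(z_j)=\mathrm{ev}(\sigma_j)$ for all $j$. Here $c\in(0,2)$, $u\in\B$, the points $z_j$ are distinct and interior, and $\sigma_j\in\mathcal U_{B_j}$. The spheres need not be distinct. For $m=0$, equation \eqref{eq:broken} is \eqref{eq:main}.

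\begin{Lemma}\label{lem:trans}
There is an $\eps$-small $\eta$ such that, for all $m$ and all $B_1,\dots,B_m$, the space $\mathcal N_\eta$ is cut out transversally. Its dimension at $(c,u,\mathbf z,\boldsymbol\sigma)$ is
\[
1+\Mas(u)+2m+\sum_j\dim\mathcal U_{B_j}-m\dim E .
\]
\end{Lemma}

\begin{proof}
\underline{Step 1:} \emph{The Coulomb frame depends smoothly on $u$.}

Trivialize $\Sigma$ over a contractible neighbourhood of the graph of a given map in $\D\times M$. This provides lifts $y_v\in W^{1,q}(\D,\Sigma)$ that depend smoothly on nearby maps $v$. Since $\varphi_v$ vanishes on $\partial\D$, the form $*d\varphi_v$ is $L^2$-orthogonal to all exact forms. So $e_v=\exp(-2\pi i\theta)\,y_v$, where $\theta$ has a prescribed value at $1$ and solves the weak Neumann problem
\[
\int_\D\langle d\theta-y_v^*\alpha,d\psi\rangle=0\qquad\text{for all }\psi\in C^\infty(\D).
\]
The solution operator of this problem is bounded from $L^q$ to $W^{1,q}$ and depends smoothly on the metric of $\D$. Hence $u\mapsto e_v$ is smooth with values in $W^{1,q}$.

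\medskip
\noindent\underline{Step 2:} \emph{The equations define smooth Fredholm sections.}

For $\mathbf z$ near a fixed $\mathbf z^0$ choose a smooth family of diffeomorphisms $\Phi_{\mathbf z}$ of $\D$. We require that $\Phi_{\mathbf z}$ is the identity near $\partial\D$ and the translation by $z_j-z_j^0$ near $z_j^0$. We take $u\circ\Phi_{\mathbf z}$ as the unknown. Then $\chi_j\circ\Phi_{\mathbf z}$ is $z-z_j^0$ times a smooth nowhere vanishing function of $(z,\mathbf z)$. So the singular factor in \eqref{eq:broken} depends smoothly on $\mathbf z$ as an element of $L^\infty$. The evaluations now take place at the fixed points $z_j^0$. With Step 1, applied to the pulled-back metrics, \eqref{eq:broken} becomes a smooth section of the bundle with fibre $L^q(u^*TE)$.

The inclusion $W^{1,q}\subset L^q$ is compact. So the linearization in $u$ is a compact perturbation of a Cauchy--Riemann operator with totally real boundary condition. Because of the constraint $u(1)=x_0$, its index is $\Mas(u)$ \cite[Appendix C]{MS}. Adding the parameters $c,\mathbf z,\boldsymbol\sigma$ and the incidence conditions gives the stated index.

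\medskip
\noindent\underline{Step 3:} \emph{Generic $\eta$ are regular.}

Let $\eta$ vary among the $\eps$-small elements of a separable Banach space that embeds continuously in $C^\infty(\D,\C\times\R^l)$ and is dense in $L^q$. Floer's spaces of smooth functions are of this kind \cite[Chapter 3]{MS}. We have $c>0$, the $X_j$ span $TM$, and the section multiplying $\eta_0$ in \eqref{eq:broken} has length $c$ almost everywhere. So the derivative of \eqref{eq:broken} with respect to $\eta$ has dense image in $L^q(u^*TE)$.

The linearization in $u$, restricted to variations that vanish at the points $z_j^0$, is still Fredholm. The sum of these two operators is therefore onto, and neither affects the incidence conditions. The values of a variation of $u$ at the distinct points $z_j^0$ can be prescribed freely. Hence the universal problem, including the incidence conditions, is transverse.

Countably many choices of $m$, of the classes $B_j$ and of $\mathbf z^0$ cover all cases. The Sard--Smale theorem now provides an $\eta$ that is regular for all of them.
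\end{proof}

\end{document}
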